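\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cs}{\ensuremath{C^{*}}}
\newcommand{\Mult}{\mathsf{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\hG}{\widehat{\mathbb{G}}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\id}{id}
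\renewcommand{\labelenumi}{\textnormal{(\alph{enumi})}}

\begin{document}

\title[Effros--Hahn for Discrete Inclusions]{The Effros--Hahn Theorem for Discrete Inclusions and Quantum Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove an Effros--Hahn theorem for inclusions $A\subset B$ of separable \cs-algebras in which $B$ is generated by $A$-bimodules of finite index. If $B$ is nuclear, or merely amenable relative to $A$, then every primitive ideal of $B$ is induced from a pure state of $A$ and an irreducible representation of its stability algebra. No type~I or freeness hypothesis is needed. The theorem covers all crossed products by amenable discrete quantum groups and all actions of coamenable compact quantum groups. It also reduces the construction of primitive ideals in crossed products by amenable locally compact groups to almost connected subgroups and Hecke algebras.
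\end{abstract}

\maketitle

\section{Introduction}

The standard way to produce primitive ideals of a crossed product is to induce them. When a group $G$ acts on a type~I algebra $A$ with well behaved orbits, every irreducible representation of $A\rtimes G$ is built from an irreducible representation of $A$ and an irreducible projective representation of its stability group \cite{Mac,Tak67}. For general orbits this is false, but Effros and Hahn \cite{EH} conjectured that, for amenable transformation groups, it survives at the level of kernels. Building on work of Sauvageot \cite{Sau}, Gootman and Rosenberg \cite{GR} proved that every primitive ideal of a separable crossed product by an amenable group is induced from the stability group of some $P\in\Prim A$. Groupoid versions are due to Renault \cite{Ren} and to Ionescu and Williams \cite{IW09}, and the topology has recently been studied by Christensen and Neshveyev \cite{CN}. Echterhoff and Williams \cite{EW}, and for Fell bundles Ionescu and Williams \cite{IW}, gave conditions under which the induced representations are irreducible. The common aim is a concrete family of irreducible representations whose kernels fill out the primitive ideal space.

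This theory rests on an action on the space $\Prim A$, which has two costs. First, it gives no information when $A$ is simple. Second, it does not apply to quantum groups, Hecke pairs or tensor categories. These send an irreducible representation to a finite direct sum of irreducible representations, so there is no action on points and no stability group. The results on ideals that we know for such symmetries assume some form of outerness or freeness. Examples are Izumi's extension \cite{Izu} of Kishimoto's theorem \cite{Kis} and the work of Hern\'andez Palomares and Nelson \cite{HN}. To our knowledge, no Effros--Hahn theorem has been available for them.

Our purpose is to prove one. We call an inclusion $A\subset B$ \emph{discrete} if $B$ is generated by $A$-bimodules of finite index. If $\varphi$ is a pure state of $A$ with support $p\in A^{**}$, then the closure $B_\varphi$ of $pBp$ is a \cs-algebra, which replaces the twisted group algebra of the stability group. Irreducible representations of $B_\varphi$ induce to irreducible representations of $B$. The main theorem (Theorem~\ref{thm:main}) says that if $B$ is nuclear, or more generally amenable relative to $A$, then \emph{every primitive ideal of $B$ is the kernel of one of these induced representations}. Equivalently, every primitive ideal comes from a pure state of $B$ whose restriction to $A$ is still pure. For abelian regular subalgebras, the ideal that such states fail to see is the opaque ideal studied in \cite{Exe21}. For the role of pure state extensions in the aperiodic case, see \cite{KM}.

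In particular, if a coamenable compact quantum group $\GG$, such as $SU_q(n)$, acts on a separable \cs-algebra, then every primitive ideal is induced from an ergodic action of $\GG$ (Theorem~\ref{thm:quantum}). This includes all crossed products by amenable discrete quantum groups. There are also consequences for non-discrete groups (Theorem~\ref{thm:hecke}) and for Fell bundles over \'etale groupoids (Theorem~\ref{thm:regular}). We do not decide when two induced ideals coincide, and we do not describe the topology.

As in Sauvageot's argument, we compare an irreducible representation $L$ with a second representation $\tau$ that keeps only the isotropy of $L$. Since there is no isotropy groupoid, we obtain $\tau$ from a conditional expectation onto $L(A)''$ (Theorem~\ref{thm:tau}). The comparison uses a result of independent interest: for the discrete inclusions of von Neumann algebras that arise, relative amenability implies an approximation property of the kind introduced by Exel \cite{Exe97} for Fell bundles (Theorem~\ref{thm:AP}). For crossed products by groups, results of this type go back to Anantharaman-Delaroche \cite{AD}. The passage from a non-normal expectation to approximately central vectors is a variant of a theorem of Bannon, Marrakchi and Ozawa \cite{BMO}. The additional point here is that the vectors must be exactly central for the subalgebra.

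The sections are arranged as follows. Section~\ref{sec:ind} introduces discrete inclusions and induction from a pure state, and Section~\ref{sec:main} states the main theorem. We construct $\tau$ in Section~\ref{sec:tau}, without using amenability. In Section~\ref{sec:amenable} we prove the approximation property and the main theorem. Section~\ref{sec:examples} contains the applications, together with examples showing that the hypotheses cannot be omitted.

\subsubsection*{Assumptions}
The \cs-algebras $A$ and $B$ are separable, and inclusions and representations are nondegenerate. Locally compact groups, groupoids and compact quantum groups are second countable. We write $\Mult(C)$ for the multiplier algebra of $C$ and $K$ for the compact operators. ``Weak'' refers to the $\sigma$-weak topology, and conditional expectations are not assumed to be normal. We use modular theory, standard forms and direct integrals as in \cite{Tak}. We often use Takesaki's theorem that a von Neumann subalgebra is the range of a conditional expectation preserving a given faithful normal state if and only if it is invariant under the modular group. We also use that a weakly closed Hilbert module of operators over a von Neumann algebra is self-dual, and hence complemented in any larger Hilbert module \cite{Pas}.

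\section{Inducing from a Pure State}\label{sec:ind}

\subsection{Discrete Inclusions}
We use the calculus of endomorphisms familiar from subfactor theory \cite{ILP,Izu}. Let $C$ be a stable \cs-algebra or a properly infinite von Neumann algebra. An \emph{endomorphism} of $C$ is a $*$-homomorphism $\theta:C\to C$ that extends strictly continuously to $\Mult(C)$ in the first case and is normal in the second. It need not be unital. Put
\[
\cI(\theta)=\{v\in\Mult(C):\theta(x)v=vx\text{ for all }x\in\Mult(C)\}.
\]
We say that $\theta$ has \emph{finite index} if there are an endomorphism $\bar\theta$ and elements $r\in\cI(\bar\theta\theta)$ and $\bar r\in\cI(\theta\bar\theta)$ such that
\begin{equation}\label{eq:conj}
\bar r^*\theta(r)=\theta(1)\quad\text{and}\quad r^*\bar\theta(\bar r)=\bar\theta(1).
\end{equation}
This class is closed under composition, under $\theta\mapsto\bar\theta$, and under direct sums $\theta_1\oplus\theta_2=s_1\theta_1(\cdot)s_1^*+s_2\theta_2(\cdot)s_2^*$, where $s_1,s_2$ are isometries with orthogonal ranges.

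An element $w$ of a $*$-algebra containing $\Mult(C)$ has \emph{type $\theta$} if
\[
xw=w\theta(x)\quad\text{for all }x\in\Mult(C).
\]
If $w,w_1,w_2$ have finite index types $\theta,\theta_1,\theta_2$ and $y,y_1,y_2\in\Mult(C)$, then
\begin{equation}\label{eq:calc}
\begin{aligned}
w_1y_1\,w_2y_2&=(w_1w_2)\,\theta_2(y_1)y_2,\\
w_1y_1+w_2y_2&=(w_1s_1^*+w_2s_2^*)\,(s_1y_1+s_2y_2),\\
(wy)^*&=(\bar r^*w^*)\,\bar\theta(y^*)r.
\end{aligned}
\end{equation}
The first factors on the right have types $\theta_2\theta_1$, $\theta_1\oplus\theta_2$ and $\bar\theta$, respectively.

\begin{definition}
An inclusion $A\subset B$ with $A$ stable is \emph{discrete} if $B$ is generated by the sets $wA$, where $w\in\Mult(B)$ runs over the elements whose type is a finite index endomorphism of $A$. In general, $A\subset B$ is discrete if $A\otimes K\subset B\otimes K$ is.
\end{definition}

\begin{remark}\label{rem:rows}
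In practice one meets rows $w=(w_1,\dots,w_n)$ in $\Mult(B)$ with $aw=w\theta(a)$ for a nondegenerate homomorphism $\theta:A\to M_n(A)$. After stabilizing, choose a row $s$ of $n$ isometries with orthogonal ranges. Then $ws^*$ has type $s\theta(\cdot)s^*$, and $w_k=(ws^*)s_k$. This type has finite index exactly when the correspondence $A^n$ defined by $\theta$ has a conjugate. That is the case when it also carries a compatible left inner product with a finite basis \cite{KPW}.
\end{remark}

\subsection{The Stability Algebra}
By a \emph{corner} of $A^\sharp\subset B^\sharp$ we mean an inclusion $qA^\sharp q\subset qB^\sharp q$, where $q\in\Mult(A^\sharp)$ is a projection. Every inclusion is a corner of its stabilization.

\begin{prop}\label{prop:stab}
Let $A\subset B$ be a discrete inclusion or a corner of one. Let $\varphi$ be a pure state of $A$, with support projection $p\in A^{**}\subset B^{**}$.
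\begin{enumerate}
\item The norm closure $B_\varphi$ of $pBp$ is a \cs-algebra with unit $p$.
\item The map $\chi\mapsto\chi(p\,\cdot\,p)$ is an affine bijection from the states of $B_\varphi$ onto the states of $B$ that extend $\varphi$.
\item The GNS representation of any such extension restricts on $A$ to a direct sum of irreducible representations.
\end{enumerate}
\end{prop}

\begin{proof}
A pure state of $qA^\sharp q$ extends to a pure state of $A^\sharp$ with the same support, and the compression of an irreducible representation by $q$ is irreducible or zero. So the assertions pass to corners, and we may assume that $A$ is stable and the inclusion is discrete. By \eqref{eq:calc}, the products $wy$ with $y\in A$ form a dense $*$-subalgebra of $B$.

Let $\pi$ be the GNS representation of $\varphi$, and let $\theta$ have finite index. We claim that $\pi\circ\theta$ is a finite direct sum of irreducible representations on its essential subspace. Suppressing $\pi$, let $f\le\theta(1)$ be a nonzero projection commuting with $\theta(A)$. Then $\bar r^*f\bar r$ commutes with $A$, so it is a scalar. Since $f=\bar r^*f\theta(r)$ by \eqref{eq:conj}, this scalar is at least $\|r\|^{-2}$. An orthogonal family of such projections therefore has at most $\|r\|^2\|\bar r\|^2$ members, which proves the claim.

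Let $w$ have type $\theta$ and let $y\in A$. The left module $A^{**}p$ is the space of $\pi$. By the claim and Kadison's transitivity theorem, there is an $a\in A$ with $\theta(a)yp=\theta(p)yp$. Then $a\,wy\,p=p\,wy\,p$, so that
\begin{equation}\label{eq:kad}
bp\cdot p(wy)p=(ba\,wy)p\quad\text{for all }b\in B.
\end{equation}
Since $pAp=\C p$, this proves (a). A state $\psi$ of $B$ extends $\varphi$ if and only if $\psi(p)=1$, and then $\psi=\psi(p\,\cdot\,p)$. This gives (b).

For (c), let $(L,\xi)$ be the GNS representation of $\psi$, and put $\mathcal V=\overline{L(A)\xi}$. The operator $L(w)|_{\mathcal V}$ intertwines $\pi\circ\theta$ with $L|_A$. Hence $\overline{L(w)\mathcal V}$ is a finite sum of irreducible subspaces, and these subspaces span the space of $L$.
\end{proof}

We call $B_\varphi$ the \emph{stability algebra} of $\varphi$. By \eqref{eq:kad}, $\overline{Bp}$ is a Hilbert $B_\varphi$-module with a left action of $B$. We write $\Ind_\varphi V$ for the representation of $B$ induced through it from a representation $V$ of $B_\varphi$. If $V$ is the GNS representation of $\chi$, then $\Ind_\varphi V$ is that of $\chi(p\,\cdot\,p)$. The extensions of $\varphi$ form a face of the state space of $B$, so $\Ind_\varphi V$ is irreducible whenever $V$ is.

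\section{The Effros--Hahn Property for Inclusions}\label{sec:main}

\begin{definition}
An inclusion as in Proposition~\ref{prop:stab} has the \emph{Effros--Hahn property} if every primitive ideal of $B$ equals $\ker\Ind_\varphi V$ for some pure state $\varphi$ of $A$ and some irreducible representation $V$ of $B_\varphi$.
\end{definition}

By Proposition~\ref{prop:stab}, it is equivalent to ask that each primitive ideal be the kernel of an irreducible representation whose restriction to $A$ is a direct sum of irreducible representations.

\begin{definition}
An inclusion $A\subset B$ is \emph{amenable} if, for every representation $L$ of $B$, there is a conditional expectation of $L(A)'$ onto $L(B)'$.
\end{definition}

If $B$ is nuclear, then each $L(B)'$ is injective \cite{BO}, so every inclusion into $B$ is amenable.

\begin{thm}\label{thm:main}
Every amenable discrete inclusion $A\subset B$ of separable \cs-algebras has the Effros--Hahn property. In particular, this holds for every discrete inclusion with $B$ separable and nuclear.
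\end{thm}

An ideal $I$ lies in $\ker\Ind_\varphi V$ exactly when $V(pIp)=0$. So the theorem has the following consequence.

\begin{cor}
Under the same hypotheses, an ideal $I$ of $B$ is determined by the ideals $\overline{pIp}$ of the stability algebras.
\end{cor}

\begin{remark}\label{rem:corner}
The Effros--Hahn property passes from $A^\sharp\subset B^\sharp$ to its corners. Indeed, a primitive ideal of $qB^\sharp q$ is the intersection of $qB^\sharp q$ with a primitive ideal of $B^\sharp$, and we can compress a suitable irreducible representation by $q$.

Amenability passes in the other direction when $q$ is full in $B^\sharp$. To see this, restrict $L(A^\sharp)'$ to the range of $L(q)$, apply the expectation for the corner, and identify the commutant of $L(qB^\sharp q)$ on that range with $L(B^\sharp)'$. It therefore suffices to prove Theorem~\ref{thm:main} when $A$ is stable.
\end{remark}

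\section{A Representation with a Normal Expectation}\label{sec:tau}

In this section $A\subset B$ is discrete and $A$ is stable. We fix an irreducible representation $L$ of $B$ on $\cH$. The von Neumann algebra $M=L(A)''$ is properly infinite, and we denote its center by $Z$.

\begin{thm}\label{thm:tau}
There is a factor representation $\tau$ of $B$, weakly contained in $L$, such that $\tau(A)''\cong M$ and such that there is a faithful normal conditional expectation of $\tau(B)''$ onto $\tau(A)''$.
\end{thm}

\subsection{The Algebra $\cB$}
Write $M=A^{**}z$ with $z$ central. If $w\in\Mult(B)$ has finite index type $\theta$, then $L(w)$ has type $x\mapsto z\theta(x)$ with respect to $M$. This endomorphism of $M$ has finite index: the equations \eqref{eq:conj} are solved by $z\bar\theta(\cdot)$, $z\bar\theta(z)r$ and $z\theta(z)\bar r$. From now on, a \emph{type} is a finite index endomorphism of $M$. For each type, $\cI(\theta)$ is a self-dual Hilbert $Z$-module with inner product $v^*v'$. We also need the normal completely positive map
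\[
E_\theta(y)=r^*\bar\theta(y)r,\qquad\text{which satisfies}\qquad E_\theta\bigl(\theta(x)y\theta(x')\bigr)=xE_\theta(y)x'.
\]
It is faithful on $\theta(1)M\theta(1)$, because $\bar r^*\theta(\bar\theta(y)r)=y\theta(1)$.

Let $\cB_0$ be the $*$-algebra generated by $M$ and the operators $L(w)$ above. Let $\cF(\theta)$ be the weak closure of the set of elements of $\cB_0$ of type $\theta$, and put $Q=\cF(\id)$. Then $Q$ is a von Neumann algebra with $Z\subset Q\subset M'$. Multiplication is separately weakly continuous, so the operations in \eqref{eq:calc} respect the spaces $\cF(\theta)$. For the same reason,
\begin{equation}\label{eq:F}
\cF(\theta)\cF(\theta)^*\subset Q,\qquad \cF(\theta)\cI(\theta)\subset Q,\qquad \bigl(\cF(\theta_1)\cI(\theta_1\theta)\bigr)^*\subset\cF(\theta).
\end{equation}
Thus
\[
\cB=\{wy: w\in\cF(\theta)\text{ for some type }\theta,\ y\in M\}
\]
is a $*$-algebra containing $\cB_0$, and its norm closure $\overline{\cB}$ contains $L(B)$.

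The argument in the next lemma comes from the theory of derivations \cite{JR,CE}.

\begin{lemma}\label{lem:fix}
Let $f\in M$ be a projection such that $fMf$ is the direct sum of a finite algebra and a type~III algebra, and let $y\in\theta(f)Mf$. Then there is a $v\in\cI(\theta)$ such that $vf$ lies in the weakly closed convex hull of the elements $\theta(u)yu^*$, with $u$ unitary in $fMf$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be a minimal nonempty weakly compact convex subset of this hull that is invariant under the maps $k\mapsto\theta(u)ku^*$. If $c$ is a central projection of $fMf$, then $k\mapsto\|kc\|$ is convex, invariant and weakly lower semicontinuous. By minimality it has a constant value $\nu(c)$ on $\mathcal C$.

Suppose that $k_1\ne k_2$ in $\mathcal C$, and put $k=(k_1+k_2)/2$ and $a=(k_1-k_2)/2$. There are a convex combination $\mathrm{Av}=\sum t_ju_j(\cdot)u_j^*$ of inner automorphisms of $fMf$, a nonzero central projection $c$ and a $\delta>0$ such that $\mathrm{Av}(a^*a)c\ge\delta c$. In the finite part this follows from Dixmier's averaging theorem and the faithfulness of the center-valued trace. In the type~III part, $a^*a$ dominates a positive multiple of a projection $f_1$ that is equivalent to $c-f_1$, where $c$ is its central support, and $c/2$ is an average of two conjugates of $f_1$.

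The element $k'=\sum t_j\theta(u_j)ku_j^*$ lies in $\mathcal C$, and
\[
k'^*k'c\le\mathrm{Av}(k^*k)c=\mathrm{Av}\bigl(\tfrac12k_1^*k_1+\tfrac12k_2^*k_2-a^*a\bigr)c\le(\nu(c)^2-\delta)c.
\]
This contradicts $\|k'c\|=\nu(c)$. So $\mathcal C$ is a single point $k_0$, and $\theta(x)k_0=k_0x$ for $x\in fMf$. Choose partial isometries $s_j$, one of which is $f$, such that $s_j^*s_j\le f$ and $\sum s_js_j^*$ is the central support of $f$. Then $v=\sum\theta(s_j)k_0s_j^*$ belongs to $\cI(\theta)$, and $vf=k_0$.
\end{proof}

Since $Z$ is central in $Q$, there is a faithful normal conditional expectation $\chi:Q\to Z$. We fix one. For $w\in\cF(\theta)$, self-duality gives a unique $v_w\in\cI(\theta)$ with
\[
v_w^*v=\chi(wv)\quad\text{for all }v\in\cI(\theta).
\]
We have $\|v_w\|\le\|w\|$. By this bound and uniqueness, $w\mapsto v_w$ is weakly continuous on bounded sets.

\begin{prop}\label{prop:Phi}
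We have $M'\cap\cB=Q$. The formula $\Phi(wy)=v_w^*y$ defines a conditional expectation $\Phi:\overline{\cB}\to M$ that extends $\chi$.
\end{prop}

\begin{proof}
Let $b=wy$. For $u\in fMf$ we have $ubu^*=w\,\theta(u)yu^*$. Suppose that $b$ commutes with $M$. Apply Lemma~\ref{lem:fix} to $\theta(f)yf$, with $f$ of central support $1$. This gives $bf=wvf$, and hence $b=wv\in Q$.

Next we show that, for any $b=wy$,
\begin{equation}\label{eq:contr}
\|v_w^*y\|\le\|b\|.
\end{equation}
After multiplying $b$ on the left by a partial isometry in $M$, we may assume that $h=v_w^*y$ is positive. Let $0<\lambda<\|h\|$. Choose a nonzero projection $f$ as in Lemma~\ref{lem:fix} with $fhf\ge\lambda f$, and let $v$ be given by that lemma for $\theta(f)yf$. Then $\|wvf\|\le\|b\|$. Since $v_w^*\theta(u)yu^*=uhu^*\ge\lambda f$ for each $u$, we also have
\[
\chi(wv)f=v_w^*vf\ge\lambda f.
\]
Let $c\in Z$ be the central support of $f$. As $wv\in M'$,
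\[
\|b\|\ge\|wvf\|=\|wvc\|\ge\|\chi(wv)c\|\ge\lambda.
\]
This proves \eqref{eq:contr}.

If $w=w_1s_1^*+w_2s_2^*$, then $v_w=s_1v_{w_1}+s_2v_{w_2}$. Together with \eqref{eq:calc} and \eqref{eq:contr}, this shows that $\Phi$ is well defined, linear and contractive. It is the identity on $M$, so it is a conditional expectation by Tomiyama's theorem.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:tau}}
Let $\tau$ be the minimal Stinespring representation of $\Phi:\overline{\cB}\to M\subset B(L^2M)$, acting on a space $\cK\supset L^2M$. Let $e_M$ be the projection onto $L^2M$, and put $\cN=\tau(\cB)''$. We also write $\tau$ for the representation $\tau\circ L$ of $B$, which is weakly contained in $L$.

By \eqref{eq:calc} and the formula for $\Phi$, each map $\Phi(b_1\,\cdot\,b_2)$ with $b_1,b_2\in\cB$ is weakly continuous on bounded subsets of $M$ and of $\cF(\theta)$. Hence $\tau$ is weakly continuous on $M$ and on each $\cF(\theta)$. It follows that $\cN=\tau(B)''$, and so $\cK$ is separable.

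The representation $\tau$ is faithful on $M$ and on $Q$. Since $\|w\|^2=\|ww^*\|$, it is isometric on each $\cF(\theta)$ by \eqref{eq:F}. We identify $M$ with $\tau(M)$. Compression by $e_M$ gives a normal conditional expectation $E:\cN\to M$ with $E\circ\tau=\Phi$. We write $\cN(\theta)$ for the set of elements of $\cN$ of type $\theta$.

\begin{lemma}\label{lem:slice}
Let $\omega$ be a faithful normal state of $M$. Let $w$ be an element of type $\theta$ in a $*$-algebra $\mathcal A\supset M$, and let $y\in M$. Then there is a $v\in\cI(\theta)$ such that
\[
\omega(\cE(wy))=\omega(\cE(wv))
\]
for every $M$-bimodule map $\cE:\mathcal A\to M$. The element $wv$ commutes with $M$.
\end{lemma}

\begin{proof}
Let $E_Z:M\to Z$ be the $\omega$-preserving expectation. By self-duality there is a $v\in\cI(\theta)$ with $v'^*v=E_Z(v'^*y)$ for all $v'\in\cI(\theta)$. Apply this with $v'=\cE(w)^*$, which lies in $\cI(\theta)$.
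\end{proof}

\begin{prop}\label{prop:N}
With the notation above, the following hold.
\begin{enumerate}
\item For each faithful normal state $\omega$ of $M$ there is a normal conditional expectation $\Sigma:\cN\to\tau(Q)$ such that $\omega\circ\cE=\omega\circ\cE\circ\Sigma$ for every normal $M$-bimodule map $\cE:\cN\to M$.
\item $E$ is faithful, and $M'\cap\cN=\tau(Q)$.
\item $\tau$ is a weak homeomorphism of $\cF(\theta)$ onto $\cN(\theta)$, and every element of $\cB$ of type $\theta$ lies in $\cF(\theta)$.
\item $\cN$ is a factor.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $\Omega=\omega^{1/2}\in L^2M$, and let $e_Q$ be the projection onto $\overline{\tau(Q)\Omega}$. For $b=wy\in\cB$, put $b^\circ=wv\in Q$ with $v$ as in Lemma~\ref{lem:slice}. Applying that lemma to the maps $\Phi(q_1^*\,\cdot\,q_2)$, with $q_1,q_2\in Q$, gives $e_Q\tau(b)e_Q=\tau(b^\circ)e_Q$. Since $Q$ acts faithfully and normally on $e_Q\cK$, compression by $e_Q$ defines a normal expectation $\Sigma$ with $\Sigma(\tau(b))=\tau(b^\circ)$. The required identity holds on $\tau(\cB)$ by the lemma, and on $\cN$ by normality.

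(b) Suppose that $T\ge0$ and $E(T)=0$. By (a), $\omega(E(\Sigma(T)))=0$, so $\Sigma(T)=0$ because $\chi$ is faithful. For $w\in\tau(\cF(\theta))$, the map $E_\theta(E(w^*\,\cdot\,w))$ is a normal $M$-bimodule map. By (a) it vanishes at $T$, and hence $E(w^*Tw)=0$. So $Twy\Omega=0$ for all such $w$ and all $y\in M$, which gives $T=0$.

Now let $T\in M'\cap\cN$, and put $T'=T-\Sigma(T)$. Applying (a) to $\cE=E(T'^*\,\cdot\,)$ gives $\omega(E(T'^*T'))=0$. Thus $T=\Sigma(T)$.

(c) By (b), $\cN(\theta)$ is a left Hilbert $\tau(Q)$-module with inner product $w_1w_2^*$. The submodule $\tau(\cF(\theta))$ is weakly closed, since its unit ball is weakly compact. For the first assertion it suffices to show that its orthogonal complement is zero.

Let $w'$ lie in that complement. Given $w_1\in\cF(\theta_1)$, put $v=E(w'\tau(w_1))^*$, which lies in $\cI(\theta_1\theta)$. By \eqref{eq:F}, $(w_1v)^*\in\cF(\theta)$, and therefore
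\[
v^*v=E\bigl(w'\tau(w_1v)\bigr)=0.
\]
So $E(w'\tau(b))=0$ for all $b\in\cB$, and $w'=0$ by (b).

If $b\in\cB$ has type $\theta$, choose $w\in\cF(\theta)$ with $\tau(w)=\tau(b)$. Then $(b-w)(b-w)^*$ lies in $M'\cap\cB=Q$ and is killed by $\tau$. Hence $b=w$.

(d) A central element of $\cN$ has the form $\tau(c)$ with $c\in Q$. For $w\in\cF(\theta)$, the element $cw-wc$ of $\cF(\theta)$ is killed by $\tau$, so it is zero. Thus $c$ commutes with $L(B)$ and is a scalar.
\end{proof}

Parts (b) and (d) complete the proof of Theorem~\ref{thm:tau}. Note that $\cK$ is the standard space $L^2\cN$ and that $e_M$ is the Jones projection of $E$.

\section{The Amenable Case}\label{sec:amenable}

We keep the notation of Section~\ref{sec:tau} and now assume that $A\subset B$ is amenable. Applied to $\tau$, this gives a conditional expectation of $M'$ onto $\cN'$ on $L^2\cN$.

\begin{thm}\label{thm:AP}
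Let $w_0\in\cN(\theta_0)$. Then there is a net of maps on $\cN$ of the form
\begin{equation}\label{eq:AP}
\Theta(T)=w'E(w^*Tw)w'^*,\qquad w,w'\text{ of the same type},\quad\Theta(1)\le1,
\end{equation}
along which $\Theta(w_0)\to w_0$ weakly.
\end{thm}

The maps \eqref{eq:AP} are $M$-bimodule maps. This is what will allow us to transport them from $\cN$ back to $\cH$. We need one lemma from modular theory.

\begin{lemma}\label{lem:kms}
Let $(\psi_j)$ be a bounded net of positive normal functionals on a von Neumann algebra $\mathcal P$. Let $z\mapsto x_z\in\mathcal P$ be an entire function that is bounded on horizontal strips. Suppose that
\[
\|\psi_j(\,\cdot\,x_t)-\psi_j(x_{t+i}\,\cdot\,)\|\to0\quad\text{for every real }t.
\]
Then $\|x_0\psi_j^{1/2}-\psi_j^{1/2}x_{i/2}\|\to0$ in $L^2\mathcal P$.
\end{lemma}

\begin{proof}
First let the net be constant, with density $d$ in Haagerup's space $L^1(\mathcal P)$ and with support $s$. The hypothesis says that $x_td=dx_{t+i}$. The function $g(z)=d^zx_{iz}d^{1-z}$ is bounded and weakly continuous for $0\le\operatorname{Re}z\le1$, and holomorphic in the interior. It satisfies $g(1+it)=g(it)$. So it extends to a bounded periodic entire function, which must be constant. Hence
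\[
d^{1/2}x_{i/2}d^{1/2}=g(0)=x_0d.
\]
Also $sx_{t+i}(1-s)=0$ for real $t$, so $sx_z(1-s)=0$ for all $z$. We can therefore cancel $d^{1/2}$ on the right, which gives $d^{1/2}x_{i/2}=x_0d^{1/2}$.

In general, let $\mathcal U$ be any ultrafilter refining the order filter. By Raynaud's theorem \cite{Ray} (see also \cite{AH}), the Banach space ultrapower $(\mathcal P_*)_{\mathcal U}$ is the predual of a von Neumann algebra containing $\mathcal P$. Its standard form is $(L^2\mathcal P)_{\mathcal U}$, with $\mathcal P$ acting termwise on both sides, and the square root of $(\psi_j)_{\mathcal U}$ is $(\psi_j^{1/2})_{\mathcal U}$. Now apply the constant case to $(\psi_j)_{\mathcal U}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AP}]
Let $J$ be the modular conjugation of $\cN$, and let $\cN_1=JM'J$ be the basic construction. Then $e_M\cN_1e_M=Me_M$, which we identify with $M$. Conjugating by $J$ gives a conditional expectation $P:\cN_1\to\cN$.

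Choose $s_1,s_2\in M$ with $s_1^*s_1=1$, $s_2^*s_2=\theta_0(1)$ and $s_1s_1^*+s_2s_2^*=1$. The type
\[
\theta=s_1(\cdot)s_1^*+s_2\theta_0(\cdot)s_2^*
\]
is unital and injective. Put $N=\theta(M)$. The map $y\mapsto s_1^*ys_1+E_{\theta_0}(s_2^*ys_2)$ is faithful and normal, and its value at $1$ is invertible in $Z$. Dividing by this value and composing with $\theta$ gives a faithful normal expectation of $M$ onto $N$.

Let $\omega$ be a faithful normal state of $M$ that is invariant under this expectation. Put $\varphi=\omega\circ E$ and $\Omega=\varphi^{1/2}$, and let $\sigma$ be the modular group of $\varphi$. It leaves both $M$ and $N$ invariant. Set
\[
Q_N=N'\cap\cN,\qquad\cD=M'\cap\cN_1,\qquad\cD_N=N'\cap\cN_1.
\]
The element $b_0=s_1w_0s_2^*$ lies in $Q_N$, and $w_0=s_1^*b_0s_2$. It is therefore enough to arrange that $\Theta(b_0)\to b_0$.

\smallskip\noindent\emph{Step 1: approximately modular functionals.}
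For $w\in\cN(\theta')$, the map $T\mapsto E_{\theta'}(e_Mw^*Twe_M)$ is a normal completely positive $M$-bimodule map from $\cN_1$ to $M$. These maps are jointly faithful, since the ranges of the operators $we_M$ span $L^2\cN$. By separability, countably many of them suffice, and we may include the one for $w=1$. Summing them with small weights and dividing by the value at $1$ gives a faithful normal expectation $\cE_0:\cN_1\to M$.

The modular group of $\psi_0=\omega\circ\cE_0$ leaves $N$ invariant, and hence also $\cD_N$. So there is a $\psi_0$-preserving expectation $\Sigma_1:\cN_1\to\cD_N$. Let $\mathcal S$ be the convex cone of finite sums
\[
\psi=\sum_k\psi_0(d_k^*\,\cdot\,d_k),\qquad d_k\in\cD.
\]
Each $\psi\in\mathcal S$ has the form $\omega\circ\cE$ for a normal $M$-bimodule map $\cE$. Since $\cD\subset\cD_N$, it also satisfies $\psi=\psi\circ\Sigma_1$.

As $\psi_0$ is faithful, the bipolar theorem shows that $\mathcal S|_{\cD}$ is weak$^*$ dense in the positive cone of $\cD^*$. Choose a net in $\mathcal S$ that converges pointwise on $\cD$ to $\varphi\circ P=\omega\circ(EP)$.

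Any $T\in\cD_N$ can be written as $T=(\bar r^*T)\theta(r)$, where $\bar r^*T$ has type $\theta\bar\theta$. By Lemma~\ref{lem:slice}, the net therefore converges to $\varphi\circ P$ on all of $\cD_N$. Hence it converges on $\cN_1$ to
\[
\varphi_1=\varphi\circ P\circ\Sigma_1.
\]
By Proposition~\ref{prop:N}(a), it converges on $\cN$ to $\varphi\circ\Sigma=\varphi$.

The map $P\circ\Sigma_1$ is a conditional expectation onto $Q_N$. So $\varphi_1(Tx)=\varphi_1(\sigma_i(x)T)$ for all $T\in\cN_1$ and all $\sigma$-entire $x\in Q_N$. Passing to convex combinations and using Mazur's theorem, we obtain a bounded net $(\psi_j)$ in $\mathcal S$ such that
\[
\|\psi_j|_{\cN}-\varphi\|\to0\quad\text{and}\quad\|\psi_j(\,\cdot\,x)-\psi_j(\sigma_i(x)\,\cdot\,)\|\to0
\]
for every entire $x\in Q_N$. Put $\zeta_j=\psi_j^{1/2}\in L^2\cN_1$ and $\Omega_j=(\psi_j|_{\cN})^{1/2}\in L^2\cN$. The Powers--St{\o}rmer inequality and Lemma~\ref{lem:kms} give
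\begin{equation}\label{eq:almost}
\|\Omega_j-\Omega\|\to0\quad\text{and}\quad\|x\zeta_j-\zeta_j\sigma_{i/2}(x)\|\to0
\end{equation}
for every entire $x\in Q_N$.

\smallskip\noindent\emph{Step 2: bimodule maps.}
For entire $x\in M$, the identity $\psi_j(Tx)=\psi_j(\sigma_i(x)T)$ holds exactly, because $\psi_j=\omega\circ\cE$ for a bimodule map $\cE$. The constant case of Lemma~\ref{lem:kms} gives
\[
x\zeta_j=\zeta_j\sigma_{i/2}(x)\quad\text{and}\quad x\Omega_j=\Omega_j\sigma_{i/2}(x).
\]
For $c\in\cN$ we have $\|\Omega_jc\|^2=\psi_j(cc^*)=\|\zeta_jc\|^2$. So $\Omega_jc\mapsto\zeta_jc$, extended by zero, is a partial isometry $V_j:L^2\cN\to L^2\cN_1$. It commutes with the left action of $M$ and the right action of $\cN$. Thus $\Theta_j(T)=V_j^*TV_j$ is a contractive $M$-bimodule map from $\cN$ to $\cN$.

Let $x\in Q_N$ be entire. By \eqref{eq:almost}, the following quantities differ by terms that tend to zero:
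\begin{align*}
\varphi(\Theta_j(b_0)x)&=\langle\Theta_j(b_0)\Omega\sigma_{i/2}(x),\Omega\rangle
\approx\langle\Theta_j(b_0)\Omega_j\sigma_{i/2}(x),\Omega_j\rangle\\
&=\langle b_0\zeta_j\sigma_{i/2}(x),\zeta_j\rangle\approx\psi_j(b_0x)\approx\varphi(b_0x).
\end{align*}
The elements $\Theta_j(b_0)$ form a bounded net in $Q_N$, and the functionals $\varphi(\,\cdot\,x)$ are dense in the predual of $Q_N$. Hence $\Theta_j(b_0)\to b_0$ weakly.

\smallskip\noindent\emph{Step 3: truncation.}
Consider the operators $h=we_Mw^*$, with $w\in\cN$ of any type. They are closed under addition, by taking direct sums, and their ranges span $L^2\cN$. The operator $h(h+\varepsilon)^{-1}$ has the same form, with $w$ replaced by $w(E(w^*w)+\varepsilon)^{-1/2}$, which has the same type as $w$. So $1$ is a strong limit of operators $h\le1$ of this form. Consequently $\Theta_j$ is a pointwise weak limit of the maps $T\mapsto V_j^*hThV_j$.

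We have $L^2\cN_1\cong L^2\cN\otimes_ML^2\cN$, so $e_ML^2\cN_1\cong L^2\cN$ as an $M$-$\cN$-bimodule. Under this identification, $e_Mw^*V_j$ is an operator on $L^2\cN$ that commutes with the right action of $\cN$. It therefore equals $w'^*$ for some $w'\in\cN$. Since $V_j$ commutes with $M$, the element $w'$ has the same type as $w$. Finally,
\[
V_j^*hThV_j=w'E(w^*Tw)w'^*,
\]
and this map has the form \eqref{eq:AP}.
\end{proof}

\begin{prop}\label{prop:kernel}
The representations $\tau$ and $L$ of $B$ have the same kernel.
\end{prop}

\begin{proof}
It suffices to show that $\|b\|\le\|\tau(b)\|$ for $b=w_0y\in\cB$, where $w_0\in\cF(\theta_0)$. Let $\Theta$ be a map as in \eqref{eq:AP}. By Proposition~\ref{prop:N}(c), its two coefficients are $\tau(w)$ and $\tau(w')$ for some $w,w'\in\cF(\theta)$. Define a completely positive $M$-bimodule map
\[
\Lambda:\cN\to B(\cH),\qquad\Lambda(T)=w'\,E\bigl(\tau(w)^*T\tau(w)\bigr)\,w'^*.
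\]
It takes values in $\cB$, and $\tau\circ\Lambda=\Theta$. Since $\Lambda(1)$ lies in $M'\cap\cB=Q$, we have $\|\Lambda\|=\|\Lambda(1)\|=\|\Theta(1)\|\le1$.

Now let $\Theta$ run through the net given by Theorem~\ref{thm:AP} for $\tau(w_0)$. The elements $\Lambda(\tau(w_0))$ of $\cB$ have type $\theta_0$, and their images under $\tau$ converge weakly to $\tau(w_0)$. By Proposition~\ref{prop:N}(c), they converge weakly to $w_0$. Hence $\Lambda(\tau(b))\to b$ weakly, and so $\|b\|\le\|\tau(b)\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Remark~\ref{rem:corner} we may assume that $A$ is stable. Let $L$ be irreducible, construct $\tau$, and let $\Omega\in L^2M$ be the square root of a faithful normal state of $M$. Choose a maximal abelian subalgebra $\mathcal A$ of $JMJ$, and a maximal abelian subalgebra $\mathcal A_1$ of $\cN'$ containing it. Using the vector state of $\Omega$, write
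\[
\mathcal A=L^\infty(Y,\mu)\subset\mathcal A_1=L^\infty(X,\nu),
\]
and disintegrate $\nu=\int\nu_y\,d\mu(y)$.

Decompose $\tau=\int^\oplus\tau_x\,d\nu(x)$ with respect to $\mathcal A_1$, and let $\psi_x$ be the state of $B$ given by the component of $\Omega$. Almost every $\tau_x$ is irreducible. Since $\cN$ is a factor, multiplication by any nonzero projection in $\cN'$ is isometric on $\cN$. So $\|\tau_x(b)\|=\|\tau(b)\|$ almost everywhere, for each $b\in B$. By separability and Proposition~\ref{prop:kernel}, $\ker\tau_x=\ker L$ for almost all $x$.

Put $\varphi_y=\int\psi_x|_A\,d\nu_y(x)$. For $f\in\mathcal A$ and $a\in A$,
\[
\int f(y)\varphi_y(a)\,d\mu(y)=\langle\tau(a)f\Omega,\Omega\rangle,
\]
and the right side is computed in $L^2M$. On that space, $\mathcal A$ is maximal abelian in the commutant of $A$. So the $\varphi_y$ are vector states of the components in a decomposition into irreducible representations, and almost all of them are pure.

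A pure state is the barycenter only of its own point mass. Hence $\psi_x|_A=\varphi_y$ for $\nu_y$-almost all $x$, for almost all $y$. Thus almost every $\psi_x$ is a pure state of $B$ that is pure on $A$ and whose GNS representation has kernel $\ker L$. Proposition~\ref{prop:stab} completes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Quantum groups}
Let $\GG$ be a compact quantum group. Write $u^s\in B(H_s)\otimes C(\GG)$ for its finite-dimensional unitary representations, with $u^{s\otimes t}=u^s_{13}u^t_{23}$. The algebra $\ell^\infty(\hG)$ of the discrete dual consists of the bounded natural families $f=(f_s)$ with $f_s\in B(H_s)$. The quantum group $\GG$ is coamenable if and only if $\hG$ is amenable \cite{Tom}. The latter means that there is a state $m$ on $\ell^\infty(\hG)$ with
\[
(\id\otimes m)\bigl((f_{s\otimes t})_t\bigr)=m(f)1\quad\text{for all $s$ and $f$.}
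\]
Compact groups, their $q$-deformations and duals of amenable discrete groups are coamenable.

An action of $\GG$ on $B$ is an injective coassociative homomorphism $\delta:B\to B\otimes C(\GG)$ such that $\delta(B)(1\otimes C(\GG))$ has dense span. Such actions are the quantum counterpart of Fell bundles over discrete groups, with the fixed point algebra as the unit fibre.

\begin{thm}\label{thm:quantum}
Let $\GG$ be a compact quantum group.
\begin{enumerate}
\item Suppose that $\hG$ acts on a separable \cs-algebra $A$, and let $B$ be the full or reduced crossed product. If $\hG$ is amenable or $B$ is nuclear, then $A\subset B$ has the Effros--Hahn property.
\item Suppose that $\GG$ is coamenable and acts on a separable \cs-algebra $B$, with fixed point algebra $A$. Then $A\subset B$ has the Effros--Hahn property, and the action descends to an ergodic action of $\GG$ on each $B_\varphi$.
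\end{enumerate}
\end{thm}

\begin{proof}
(a) Up to replacing $\GG$ by its opposite, the action is given by nondegenerate homomorphisms $\alpha_s:A\to B(H_s)\otimes A$. The algebra $B$ is the closed span of the products of elements of $A$ with entries of unitaries $W_s\in B(H_s)\otimes\Mult(B)$. These unitaries are images of the $u^s$, and they satisfy
\[
(1\otimes a)W_s=W_s\alpha_s(a).
\]
Solutions of the conjugate equations for $s$ and $\bar s$ also solve them for $\alpha_s$ and $\alpha_{\bar s}$. So the inclusion is discrete by Remark~\ref{rem:rows}, applied to the rows of the $W_s$. This settles the nuclear case.

Suppose that $\hG$ is amenable, and work in a representation $L$ of $B$. For $T\in L(A)'$, the operator $\gamma_t(T)=W_t(1\otimes T)W_t^*$ commutes with $1\otimes L(A)$. Put
\[
P(T)=(m\otimes\id)\bigl((\gamma_t(T))_t\bigr)\in L(A)'.
\]
Since $W_{s,13}\gamma_t(T)_{23}W_{s,13}^*=\gamma_{s\otimes t}(T)$, the invariance of $m$ gives $\gamma_s(P(T))=1\otimes P(T)$. So $P$ is a conditional expectation onto $L(B)'$, and Theorem~\ref{thm:main} applies.

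(b) Let $A^\sharp=B\rtimes\GG$. By Baaj--Skandalis duality \cite{BS}, the crossed product of $A^\sharp$ by the dual action is $B^\sharp=B\otimes K(L^2\GG)$. The projection $q$ onto the constants in $L^2\GG$ is a multiplier of $A^\sharp$, and the corresponding corner is $A\subset B$. So the first assertion follows from (a) and Remark~\ref{rem:corner}.

The normal extension $B^{**}\to B^{**}\mathbin{\bar\otimes}C(\GG)^{**}$ of $\delta$ sends $p$ to $p\otimes1$. Hence $pbp\mapsto(p\otimes1)\delta(b)(p\otimes1)$ is an action on $B_\varphi$. Averaging with the Haar state shows that its fixed point algebra is $pAp=\C p$.
\end{proof}

For instance, suppose in (b) that every $B_\varphi$ is simple. Then $\ker\Ind_\varphi V$ does not depend on $V$, and it is the kernel of the GNS representation of the invariant extension of $\varphi$. So every ideal of $B$ is $\GG$-invariant. This applies to crossed products by free actions, meaning those for which no irreducible representation $\pi$ of $A$ is contained in $(\id\otimes\pi)\circ\alpha_s$ for a nontrivial irreducible $s$. In that case $B_\varphi=\C$ for all $\varphi$.

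\subsection{Locally compact groups}
An open subgroup $O$ of a locally compact group $G$ is \emph{commensurated} if each double coset $OgO$ is a finite union of left cosets. Every $G$ has an almost connected subgroup of this kind, namely the preimage of a compact open subgroup of its group of components.

\begin{thm}\label{thm:hecke}
Let $(D,G,\alpha)$ be a separable dynamical system, and let $O$ be an open commensurated subgroup of $G$. Suppose that $G$ is amenable or that $D\rtimes G$ is nuclear. Then every primitive ideal of $D\rtimes G$ is the kernel of an irreducible representation whose restriction to $D\rtimes O$ is a direct sum of irreducible representations.
\end{thm}

\begin{proof}
Put $A=D\rtimes O$ and $B=D\rtimes G$. Restriction of functions gives a conditional expectation $E_O:B\to A$. Write $OgO$ as the disjoint union of cosets $g_1O,\dots,g_nO$. The row $w=(u_{g_1},\dots,u_{g_n})$ of canonical unitaries satisfies $aw=w\theta(a)$, where $\theta(a)=E_O(w^*aw)$.

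The corresponding bimodule $X_g$ is the closure of $C_c(OgO,D)$. It has the left inner product $E_O(xy^*)$, and representatives of the right cosets in $OgO$ give a finite basis for it. So the inclusion is discrete by Remark~\ref{rem:rows}.

Suppose that $G$ is amenable, and let $L=\rho\rtimes U$. For $T\in L(A)'$, the map $gO\mapsto U_gTU_g^*$ is a bounded function from $G/O$ to $\rho(D)'$. Averaging it with an invariant mean gives an expectation onto $L(B)'$. Now apply Theorem~\ref{thm:main}.
\end{proof}

Here $B_\varphi$ is the closed span of the spaces $pX_gp$, one for each double coset. They are finite-dimensional by the proof of Proposition~\ref{prop:stab}. So $B_\varphi$ plays the role of the Hecke algebra of the GNS representation of $\varphi$.

\subsection{Regular inclusions and Fell bundles}
An inclusion $A\subset B$ is \emph{regular} if $B$ is generated by closed $A$-subbimodules $X$ with $X^*X\subset A$ and $XX^*\subset A$.

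\begin{thm}\label{thm:regular}
A separable regular inclusion is a corner of a discrete inclusion. If it is amenable, then it has the Effros--Hahn property.
\end{thm}

\begin{proof}
We use the standard passage to an enveloping action. Choose countably many generating bimodules $X_s$, and let $\Gamma$ be the free group on the indices. Put $X_e=A$ and $X_{s^{-1}}=X_s^*$. For a reduced word $g$, let $X_g$ be the closed span of the corresponding product. Then $X_gX_h\subset X_{gh}$.

Let $A^\sharp$ be the closed span of the spaces $X_{g^{-1}h}\otimes e_{g,h}$ in $B^\sharp=B\otimes K(\ell^2\Gamma)$. The unitaries $1\otimes\lambda_g$ normalize $A^\sharp$, and the sets $(1\otimes\lambda_g)A^\sharp$ have dense span in $B^\sharp$. So $A^\sharp\subset B^\sharp$ is discrete. The projection $1\otimes e_{e,e}$ is full in $B^\sharp$, and its corner is $A\subset B$. Apply Remark~\ref{rem:corner} and Theorem~\ref{thm:main}.
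\end{proof}

This covers every separable Fell bundle over an \'etale groupoid whose \cs-algebra is nuclear, with $A$ the algebra over the unit space. In that setting $B_\varphi$ is generated by a projective representation of the stability group of the GNS representation of $\varphi$. So induction from $B_\varphi$ is Mackey's construction.

\subsection{The limits of the theorem}
Amenability cannot be dropped; compare \cite{EPZ}. Let $\Gamma$ be a countable nonamenable group, let $X=\{0,1\}^\Gamma$ carry the uniform product measure, and let $L$ be the irreducible representation of $C(X)\rtimes\Gamma$ on $L^2(X)$. On the complement of the constants, the representation of $\Gamma$ is contained in a multiple of the regular one. By Kesten's criterion, the image of $L$ contains the projection onto the constants, and hence all compact operators. So $L$ is the only irreducible representation with its kernel, and $L|_{C(X)}$ has no irreducible subrepresentation.

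Discreteness cannot be dropped either. The same reasoning applies to the nuclear algebra $C[0,1]+K(L^2[0,1])$ and its subalgebra $C[0,1]$.

Finally, in Theorem~\ref{thm:hecke} one cannot continue from $D\rtimes O$ down to $D$ by Mackey's method, even when $G$ is compact.

\begin{prop}
Let $G=\T^2\rtimes\Z/4\Z$ act on an irrational rotation algebra $D$ by the gauge action and the rotation of $\Z^2$ through a right angle. Then $D\rtimes G$ has a primitive ideal that is not the kernel of any representation $\Ind_H^G(\rho\rtimes V)$ with $H$ closed and $\rho$ of type~I.
\end{prop}

\begin{proof}
Let $L$ be the canonical covariant representation on $\ell^2(\Z^2)$, the GNS space of the trace. Each weight of $\T^2$ occurs once, and the vector $\delta_0$ is $G$-fixed and cyclic. So $L(D\rtimes G)$ is the algebra of compact operators, and every representation with kernel $\ker L$ is a multiple of $L$. Let $\kappa$ be the character of order two of $G/\T^2$. Then $L\otimes\kappa$ has no $G$-fixed vector, so its kernel differs from that of $L$.

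Suppose that $\Ind_H^G(\rho\rtimes V)$ has kernel $\ker L$. Then $\rho\rtimes V$ and $\rho\rtimes(V\otimes\kappa)$ have different kernels. Hence $\kappa|_H\ne1$, and $D\rtimes H$ is not simple. By the first fact, the Lie algebra of $H$ is invariant under the rotation. So either $H=G$ or $H$ is finite.

Suppose that $H$ is finite and that some $h\in H\setminus\{e\}$ is implemented by a unitary of $D$. If $R$ is the rotation part of $h$, then the moduli of the Fourier coefficients of this unitary are invariant under translation by $(1-R)\Z^2$. This forces $R=1$. But the nontrivial inner gauge automorphisms have infinite order. So $H$ acts by outer automorphisms, and $D\rtimes H$ is simple by Kishimoto's theorem \cite{Kis}, a contradiction.

Therefore $H=G$. Then $\rho$ is a multiple of the trace representation, which is of type~II$_1$.
\end{proof}

\end{document}
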